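# Unitarity of Landau-Ginzburg vertex algebras and the Landau-Ginzburg/conformal field theory correspondence

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper is about the Landau-Ginzburg/conformal field theory (LG/CFT) correspondence for an arbitrary potential. The prediction goes back to [Mar, VW, LVW]. A quasi-homogeneous polynomial $W$ with an isolated singularity and weights $q_1,\dots,q_n$ should determine a unitary $N=2$ superconformal field theory. Its central charge should be $3c_W$, where $c_W=\sum_i(1-2q_i)$, and its chiral ring should be the Jacobi ring of $W$.

At the level of defects, the correspondence has been tested by comparing matrix factorizations with representations of a vertex algebra that is known beforehand. This gives a tensor equivalence for $x^d$ [RC, DRCR, RCW] and a match of algebra objects for the simple singularities [RC, CRCR]. The thesis [RC], which is our starting point, stresses the lack of a general mathematical statement. One obstacle is that for most potentials no conformal field theory is available for comparison.

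There is, however, a candidate for a large part of its space of states. Following [FGLS, Wi], the potential defines a differential on a free $\beta\gamma bc$-system. The cohomology $H(W)$ is a vertex superalgebra with an action of the $N=2$ superconformal algebra. It should consist of all states that are chiral primary for the right-moving algebra, with arbitrary left-moving excitations. The correspondence therefore predicts that $H(W)$ is a *unitary* representation, although the complex computing it is not unitary. In one variable this is known.

**Theorem** (Feigin–Semikhatov [FS]). *$H(x^d)$ is a direct sum of $d-1$ irreducible unitary representations of the $N=2$ algebra.*

Tensor products then cover the Fermat potentials. For general $W$, the chiral ring and the Euler characteristic of $H(W)$ were computed in [Wi, KYY, GM], and further examples were studied in [De]. The method of [FS] uses the representation theory of minimal models, which requires central charge below $3$. Above $3$, even two unitary irreducible representations can have a non-split extension. Our main result is that the prediction holds for every potential, and in every twisted sector.

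**Theorem (3.5).** *Let $W$ be a potential and $g$ a diagonal symmetry of $W$ of finite order. Then $H(W)$ and its $g$-twisted sector $H(W,g)$ are direct sums of irreducible unitary representations of the $N=2$ algebra of central charge $3c_W$. The multiplicities of the short representations are given by the Jacobi rings of restrictions of $W$ to fixed subspaces. All other summands are irreducible Verma modules, and these can occur only if $c_W\ge1$.*

For simple singularities this determines the whole representation. Let $U_{l,m}$ denote the Neveu-Schwarz representations of the $N=2$ minimal model.

**Theorem (4.2).** *If $W$ is a simple singularity, then $H(W)\cong\bigoplus_{l,\bar l}Z_{l\bar l}\,U_{l,\bar l}$, where $\bar l$ records the right-moving charge. The matrix $Z$ is the Cappelli–Itzykson–Zuber modular invariant of the same ADE type as $W$.*

Thus the entire modular invariant is computed from the polynomial. This includes the off-diagonal entries, which cancel in the elliptic genera compared in [DAY, KYY]. The method also applies to the Calabi-Yau phase.

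**Theorem (5.1).** *The cohomology of the chiral de Rham complex of a compact Kähler manifold with trivial canonical bundle is a unitary representation of the $N=2$ algebra.*

The proof has two parts. Because the singularity is isolated, the cohomology does not depend on the picture of the $\beta\gamma$-system. Choosing the picture suitably makes any one of the supersymmetric energy bounds visible. We then show that these bounds, together with a vanishing condition on the states that saturate them, imply unitarity and complete reducibility. We do not construct the full non-chiral field theory; see the Outlook.

Section 1 reviews the $N=2$ algebra. Section 2 defines $H(W,g)$ and proves the energy bounds. Section 3 contains the unitarity criterion and the main theorem. Sections 4 and 5 treat simple singularities and Calabi-Yau manifolds. One proof from Section 3 is given in the Appendix.

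## 1. Representation-theoretic background

**Definition 1.1.** The *Neveu-Schwarz $N=2$ algebra* of central charge $3\hat c\in\mathbb R$ has even generators $L_m,J_m$ $(m\in\mathbb Z)$ and odd generators $G^\pm_r$ $(r\in\mathbb Z+\frac12)$. The non-zero brackets are

$$[L_m,L_{m'}]=(m-m')L_{m+m'}+\tfrac{\hat c}4(m^3-m)\delta_{m+m',0},\qquad [J_m,J_{m'}]=\hat c\,m\,\delta_{m+m',0},$$

$$[L_m,J_{m'}]=-m'J_{m+m'},\qquad[L_m,G_r^\pm]=(\tfrac m2-r)G^\pm_{m+r},\qquad[J_m,G^\pm_r]=\pm G^\pm_{m+r},$$

$$\{G^-_r,G^+_s\}=2L_{r+s}-(r-s)J_{r+s}+\hat c\,(r^2-\tfrac14)\delta_{r+s,0}.$$

We write $\mathcal U$ for its enveloping algebra. Isomorphisms of $\mathcal U$-modules are not required to preserve parity.

**Definition 1.2.** Let $M$ be a $\mathcal U$-module.

- $M$ is *unitary* if it has a positive definite Hermitian form with $L_m^\dagger=L_{-m}$, $J_m^\dagger=J_{-m}$ and $(G^\pm_r)^\dagger=G^\mp_{-r}$.
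- $M$ is *of finite type* if $L_0$ and $J_0$ are diagonalizable with real eigenvalues, and the part of $M$ with $L_0\le C$ is finite-dimensional for every $C$.

A *weight vector* is a joint eigenvector of $L_0$ and $J_0$. For $M$ of finite type, $M^\vee$ is the direct sum of the duals of the weight spaces. It is a module through the linear anti-automorphism of $\mathcal U$ given by the same formulas as $\dagger$.

A highest weight vector is a weight vector killed by all generators of positive index. If its weight is real, the module it generates carries a unique Hermitian form, possibly degenerate, with the above adjoints and in which the generator has norm $1$. The radical of this form is the maximal proper submodule.

The following operators are our main tool:

$$E_k:=\tfrac12\{G^-_{k+1/2},G^+_{-k-1/2}\}=L_0-(k+\tfrac12)J_0+\tfrac{\hat c}2k(k+1),\qquad k\in\mathbb Z.\tag{1.1}$$

Both $G^-_{k+1/2}$ and $G^+_{-k-1/2}$ commute with $E_k$. Moreover

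$$E_{k-1}-E_k=J_0-k\hat c,\qquad E_{k+1}-E_k=\hat c-(J_0-k\hat c).\tag{1.2}$$

**Definition 1.3.** A *$k$-ground state* is a non-zero weight vector in $\ker E_k$. Its *reduced charge* is its eigenvalue under $J_0-k\hat c$.

The *spectral flow* automorphisms $\sigma^k$ are given by

$$G^\pm_r\mapsto G^\pm_{r\mp k},\qquad J_m\mapsto J_m-k\hat c\,\delta_{m,0},\qquad L_m\mapsto L_m-kJ_m+\tfrac{\hat c}2k^2\delta_{m,0}.$$

They commute with $\dagger$ and send $E_j$ to $E_{j+k}$. Let $S(k,\rho)$ be the module whose pullback along $\sigma^k$ is irreducible of highest weight $(L_0,J_0)=(\rho/2,\rho)$. It is generated by a $k$-ground state of reduced charge $\rho$. We call these modules *short*.

We will use one consequence of the determinant formula.

**Theorem 1.4** ([BFK]; see also [KW]). *The Verma module of highest weight $(\Delta,\rho)$ is irreducible if none of the following numbers vanishes:*

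$$A_r=2\Delta-2r\rho+(\hat c-1)(r^2-\tfrac14),\qquad r\in\mathbb Z+\tfrac12,$$

$$B_{a,b}=2(\hat c-1)\Delta-\rho^2-\tfrac14(\hat c-1)^2+\tfrac14\big((\hat c-1)a+b\big)^2,\qquad a\in\mathbb Z_{>0},\ b\in2\mathbb Z_{>0}.$$

## 2. The vertex algebra of a potential

### 2.1 Basic definitions

**Definition 2.1.** Give the variables $x_1,\dots,x_n$ rational weights $q_i\in(0,1)$. A *potential* is a polynomial $W\in\mathbb C[x_1,\dots,x_n]$, homogeneous of weight $1$, whose Jacobi ring $\mathrm{Jac}(W)=\mathbb C[x]/(\partial_1W,\dots,\partial_nW)$ is finite-dimensional.

Let $\mathcal F$ be the free vertex superalgebra generated, for $1\le i\le n$, by the even fields

$$\gamma_i(z)=\sum_a x_{i,a}z^a,\qquad\beta_i(z)=\sum_a y_{i,a}z^{-a-1}$$

and the odd fields

$$\lambda_i(z)=\sum_b\xi_{i,b}z^b,\qquad\psi_i(z)=\sum_b\eta_{i,b}z^{-b-1}.$$

The only non-zero brackets are $[y_{i,a},x_{i,a}]=1$ and $\{\eta_{i,b},\xi_{i,b}\}=1$. By [FGLS, Wi, KYY], the fields

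$$G^+=\sum_i\big((1-q_i)\lambda_i\,\partial\gamma_i-q_i\gamma_i\,\partial\lambda_i\big),\qquad G^-=2\sum_i\beta_i\psi_i\tag{2.1}$$

generate an action of the $N=2$ algebra with $\hat c=c_W$. Here $G^\pm(z)=\sum_r G^\pm_rz^{-r-3/2}$. Put

$$Q=\operatorname{Res}_z\sum_i\partial_iW(\gamma(z))\,\psi_i(z).$$

This is an odd derivation of square zero. It kills $\gamma_i$ and $\psi_i$, and

$$Q\lambda_i=\partial_iW(\gamma),\qquad Q\beta_i=-\sum_j\partial_i\partial_jW(\gamma)\psi_j.$$

Euler's identity gives $QG^+=\partial\big(W-\sum_i q_i\gamma_i\partial_iW\big)=0$, and the symmetry of the Hessian gives $QG^-=0$. So $Q$ supercommutes with the $N=2$ algebra.

**Definition 2.2.** The *Landau-Ginzburg vertex algebra* of $W$ is $H(W):=H(\mathcal F,Q)$.

Let $g=\operatorname{diag}(e^{2\pi i\alpha_1},\dots,e^{2\pi i\alpha_n})$, with $\alpha\in\mathbb Q^n$, be a symmetry of $W$. We now let the indices run over $a\in\alpha_i+\mathbb Z$ and $b\in-\alpha_i+\mathbb Z$. A module over these modes on which the four series are fields is a twisted $\mathcal F$-module [Li]. The fields (2.1) and the integrand of $Q$ involve only integral powers of $z$. Hence such a module is a complex with an action of the Neveu-Schwarz algebra.

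For $p\in\alpha+\mathbb Z^n$, let $\mathcal F_p$ be the Fock module generated by a vector killed by

$$x_{i,a}\ (a<p_i),\qquad y_{i,a}\ (a\ge p_i),\qquad\xi_{i,b}\ (b<0),\qquad\eta_{i,b}\ (b\ge0).$$

The vector $p$ is called the *picture* [FMS]. For $\alpha=0$ we have $\mathcal F_0=\mathcal F$. We set $H(W,g):=H(\mathcal F_\alpha,Q)$. The next result shows in particular that this depends only on $g$.

### 2.2 Change of picture

**Proposition 2.3.** *For all $p\in\alpha+\mathbb Z^n$ there is an isomorphism of $\mathcal U$-modules $H(\mathcal F_p,Q)\cong H(W,g)$.*

*Proof.* It suffices to compare $p$ with $p+e_i$. Put $x=x_{i,p_i}$. The module $\mathcal F_p$ has a tensor factor $\mathbb C[x]$, on which $y_{i,p_i}$ acts as $\partial/\partial x$. Replacing this factor by $\mathbb C[x,x^{-1}]$ gives an exact sequence of twisted $\mathcal F$-modules

$$0\longrightarrow\mathcal F_p\longrightarrow\mathcal F_p[x^{-1}]\longrightarrow\mathcal F_{p+e_i}\longrightarrow0.\tag{2.2}$$

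We show that the middle term is acyclic.

Since $\mathrm{Jac}(W)$ is graded and finite-dimensional, $x_i^\nu=\sum_jf_j\,\partial_jW$ for some $\nu>0$ and polynomials $f_j$. Let $K$ and $T$ be the coefficients of $z^{\nu p_i}$ in $\sum_jf_j(\gamma(z))\lambda_j(z)$ and in $\gamma_i(z)^\nu$, respectively. Then $\{Q,K\}=T$.

Write $T=x^\nu+T'$. The indices in each monomial of $T'$ have average $p_i$ and are not all equal. So the monomial contains some $x_{i,a}$ with $a<p_i$, which acts as $-\partial/\partial y_{i,a}$. Hence $x^{-\nu}T'$ strictly lowers the total degree in the variables $y_{i,a}$, $a<p_i$, and is locally nilpotent. Thus $T$ is an invertible null-homotopic chain map of $\mathcal F_p[x^{-1}]$, and this complex is acyclic.

The connecting map of (2.2) is therefore bijective. It commutes with the even generators of $\mathcal U$ and anticommutes with the odd ones. Composing it with the parity operator gives the required isomorphism. $\square$

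For $W=x^d$, independence of the picture was found in [FS] as a consequence of the computation of the cohomology.

When $\alpha=0$ we grade $\mathcal F_p$ as follows. The generator has degree $\sum_ip_i$, the $\eta$ have degree $1$, the $\xi$ have degree $-1$, and the even modes have degree $0$. Then $Q$ has degree $1$, and the connecting maps of (2.2) have degree $0$. The *right-moving charge*

$$R:=J_0+\deg$$

acts on $H(W)$ and commutes with $\mathcal U$.

### 2.3 Ground states

For $k\in\mathbb Z$, define $\theta_i\in[0,1)$ by $\theta_i\equiv kq_i-\alpha_i \bmod\mathbb Z$. Let $W_k$ be the restriction of $W$ to the variables with $\theta_i=0$, that is, to the fixed space of the symmetry $\operatorname{diag}(e^{2\pi i\theta_i})$. The derivatives $\partial_iW$ with $\theta_i\ne0$ vanish on this space, so $W_k$ is again a potential. If there are no fixed variables, then $\mathrm{Jac}(W_k)=\mathbb C$.

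**Proposition 2.4.** *The module $H(W,g)$ is of finite type, and for each $k\in\mathbb Z$ the following hold.*

1. *The eigenvalues of $E_k$ are non-negative.*
2. *$\ker E_k\cong\mathrm{Jac}(W_k)$, and this space is concentrated in one parity.*
3. *The ground state given by an element of weight $e$ of $\mathrm{Jac}(W_k)$ has reduced charge*

$$\rho=e+\sum_{\theta_i\ne0}(\theta_i-q_i).\tag{2.3}$$

*If $\alpha=0$, its right-moving charge is*

$$R=e+\sum_{\theta_i\ne0}(1-\theta_i-q_i).\tag{2.4}$$

*Proof.* Expanding (2.1) gives

$$G^+_{-k-1/2}=\sum_{i,a}(a-kq_i)\,x_{i,a}\xi_{i,k-a},\qquad G^-_{k+1/2}=2\sum_{i,a}y_{i,a}\eta_{i,k-a}.$$

Taking the anticommutator, we obtain in every picture

$$E_k=\sum_{i,a}(a-kq_i)\big(x_{i,a}y_{i,a}+\eta_{i,k-a}\xi_{i,k-a}\big).\tag{2.5}$$

The monomial basis of $\mathcal F_p$ diagonalizes all terms. The operator $x_{i,a}y_{i,a}$ has eigenvalues $0,1,2,\dots$ for $a\ge p_i$, and $-1,-2,\dots$ for $a<p_i$. The operator $\eta_{i,b}\xi_{i,b}$ has eigenvalues $0$ and $1$. On a given monomial, the bracket in (2.5) vanishes for all but finitely many $a$. Commutation with $E_k$ gives $x_{i,a}$ the weight $a-kq_i$ and $\xi_{i,b}$ the weight $b-k(1-q_i)$. The modes $y_{i,a}$ and $\eta_{i,b}$ have the opposite weights.

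*Part 1.* By Proposition 2.3 we may take $p_i$ to be the least element of $\alpha_i+\mathbb Z$ with $p_i\ge kq_i$. Then every term of (2.5) is non-negative.

*Part 2.* In this picture, let $\Omega$ be the monomial on which

$$x_{i,a}y_{i,a}=\begin{cases}0&a\ge kq_i\\-1&a<kq_i,\end{cases}\qquad\qquad\eta_{i,k-a}\xi_{i,k-a}=\begin{cases}0&a>kq_i\\1&a\le kq_i.\end{cases}$$

By (2.5), the kernel of $E_k$ in $\mathcal F_p$ is

$$\Big(\mathbb C[x_{i,kq_i}:\theta_i=0]\otimes\Lambda[\xi_{i,k-kq_i}:\theta_i=0]\Big)\,\Omega.$$

Each monomial of $Q$ is a product of supercommuting modes of total $E_k$-weight zero. If one factor has non-zero weight, then some factor has negative weight. That factor kills the kernel, because $E_k\ge0$. The remaining monomials form the Koszul differential of the regular sequence $(\partial_iW_k)_{\theta_i=0}$. Its cohomology is $\mathrm{Jac}(W_k)\,\Omega$. Since $E_k$ is diagonalizable and commutes with $Q$, this is the kernel of $E_k$ in cohomology.

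*Part 3.* By (1.2), the reduced charge of a $k$-ground state is its $E_{k-1}$-eigenvalue. Apply (2.5), with $k-1$ in place of $k$, to $\Omega$. The bracket vanishes unless $kq_i-1<a<kq_i$. In that case $\theta_i\ne0$, $a=kq_i-\theta_i$, and the term equals $\theta_i-q_i$. The mode $x_{i,kq_i}$ has $E_{k-1}$-weight $q_i$. This proves (2.3). For $\alpha=0$,

$$\deg\Omega=\sum_i\big(\lceil kq_i\rceil-\lceil k(1-q_i)\rceil\big)=-kc_W+\sum_{\theta_i\ne0}(1-2\theta_i).$$

Adding $J_0=\rho+kc_W$ gives (2.4).

*Finite type.* The operators $2L_0=E_0+E_{-1}$ and $J_0=E_{-1}-E_0$ are diagonalizable with real eigenvalues. Fix an irrational $\varepsilon\in(0,1)$ and put $E=(1-\varepsilon)E_0+\varepsilon E_{-1}$. Now take $p_i$ least with $p_i+\varepsilon q_i>0$. All even creation operators of $\mathcal F_p$ then have positive $E$-weight. Below any bound there are only finitely many creation operators, even or odd. So the part of $\mathcal F_p$ with $E\le C$ is finite-dimensional. On cohomology, part 1 gives $E\le2L_0$, and the claim follows. $\square$

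**Remark 2.5.** Formulas (2.3) and (2.4) are the charges predicted by Vafa [Va]. The spaces $\mathrm{Jac}(W_k)$ also occur for matrix factorizations, as the morphisms from the unit defect to a twisted unit defect [PV]. For invertible potentials of Calabi-Yau type, bounds corresponding to $E_0,E_{-1}\ge0$ were proved by Borisov in a lattice model [Bor].

## 3. Unitarity

### 3.1 A criterion

**Theorem 3.1.** *A $\mathcal U$-module $M$ of finite type is unitary if and only if, for all $k\in\mathbb Z$,*

- **(U1)** *the eigenvalues of $E_k$ are non-negative, and*
- **(U2)** *$G^+_{-k-1/2}$ and $G^-_{k+1/2}$ vanish on $\ker E_k$.*

*In this case $M$ is a direct sum of short modules and irreducible Verma modules. The latter can occur only if $\hat c\ge1$.*

Necessity is clear from (1.1). The irreducible unitary modules were listed in [BFK]. Here $M$ is not assumed to be irreducible or completely reducible, or to carry any form.

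Conditions (U1) and (U2) pass to submodules, to $M^\vee$, and to pullbacks along $\sigma^k$.

### 3.2 Proofs

The main step concerns modules generated by a ground state. The grading we use measures the distance from the extremal vectors studied in [FST].

**Proposition 3.2.** *Suppose that $L_0,J_0$ are diagonalizable on $M$ with real eigenvalues, and that* (U1) *and* (U2) *hold. If $v$ is a $k$-ground state of reduced charge $\rho$, then $\mathcal Uv$ is unitary and isomorphic to $S(k,\rho)$. The kernel of $E_k$ in it is $\mathbb Cv$.*

*Proof.* By spectral flow we may take $k=0$. Put $P=\mathcal Uv$.

*Step 1: a bigrading.* By (U1), $v$ is killed by every generator that lowers $E_0$. By (U2), it is killed by $G^+_{-1/2}$ and $G^-_{1/2}$. So $v$ is a highest weight vector. The module $P$ is spanned by ordered monomials in

$$L_{-m},\qquad J_{-m},\qquad G^+_{-m-1/2},\qquad G^-_{-m+1/2}\qquad(m\ge1)$$

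applied to $v$. Each of these four operators raises $E_0$ by $m$. In particular $\ker E_0=\mathbb Cv$.

For integers $t,j$, let $P_{t,j}$ be the subspace on which

$$J_0=\rho+j,\qquad E_0=t+\tfrac12j(j-1).$$

Odd generators cannot be repeated in an ordered monomial, so $E_0\ge\frac12|j|(|j|+1)$ in charge $\rho+j$. Hence

$$P_{t,j}\ne0\quad\Longrightarrow\quad t\ge\max(j,0).\tag{3.1}$$

If $t=\max(j,0)$, then $P_{t,j}$ is spanned by a single vector $v_j$. Here $v_0=v$ and

$$v_j=G^+_{-j-1/2}\cdots G^+_{-3/2}v\quad(j>0),\qquad v_j=G^-_{j+1/2}\cdots G^-_{-1/2}v\quad(j<0).\tag{3.2}$$

Comparing weights also gives

$$G^+_{-j-1/2}P_{t,j}\subset P_{t,j+1},\qquad G^-_{j+1/2}P_{t,j}\subset P_{t-1,j-1}.\tag{3.3}$$

*Step 2: if $P_{t,j}\ne0$ and $(t,j)\ne(0,0)$, then $E_j>0$ on $P_{t,j}$.* Put $\rho'=\rho+j(1-\hat c)$, the eigenvalue of $J_0-j\hat c$ on this space. By (1.1),

$$E_j=t-\tfrac j2(\rho+\rho'+1-\hat c)\qquad\text{on }P_{t,j}.$$

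Suppose that this number is zero. If $j=0$ then $t=0$, so $j\ne0$. Applying (U1) and (1.2) to $v$ and to $P_{t,j}$ gives

$$0\le\rho\le\hat c,\qquad0\le\rho'\le\hat c.$$

Let $j>0$. Then $t\ge j$ gives $\rho+\rho'\ge\hat c+1$. On the other hand $\rho'\le1$. This is clear if $\hat c\le1$, and otherwise $\rho'\le\rho+1-\hat c\le1$. Therefore $\rho=\hat c$, $\rho'=1$ and $t=j$. Now $E_1v=0$, so $G^+_{-3/2}v=0$ by (U2). Hence $P_{t,j}=\mathbb Cv_j=0$, a contradiction.

Let $j<0$. Then $t\ge0$ gives $\rho+\rho'\le\hat c-1$. On the other hand $\rho'\ge\hat c-1$. This is clear if $\hat c\le1$, and otherwise it follows from $\rho'=\rho+|j|(\hat c-1)$. Therefore $\rho=0$, $\rho'=\hat c-1$ and $t=0$. Now $E_{-1}v=0$, so $G^-_{-1/2}v=0$ by (U2). Again $P_{t,j}=\mathbb Cv_j=0$, a contradiction.

*Step 3: positivity.* Give $P$ its Hermitian form with $\langle v,v\rangle=1$. The spaces $P_{t,j}$ are mutually orthogonal. We show that each is positive definite, by induction on $t$ and, for fixed $t$, by descending induction on $j$. This is possible by (3.1).

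The case $(0,0)$ is clear. Otherwise let $0\ne u\in P_{t,j}$, and put $u^+=G^+_{-j-1/2}u$ and $u^-=G^-_{j+1/2}u$. By (1.1),

$$2\langle u,E_ju\rangle=\langle u^+,u^+\rangle+\langle u^-,u^-\rangle.$$

By (3.3), the induction hypothesis applies to $u^+$ and $u^-$. They are not both zero, since $E_ju\ne0$ by Step 2. So the right-hand side is positive, and Step 2 gives $\langle u,u\rangle>0$.

The form on $P$ has zero radical, so $P$ is irreducible. $\square$

The case without ground states follows from the determinant formula. The proof is given in Appendix A.

**Proposition 3.3.** *Let $P$ be a highest weight module with real highest weight on which all $E_k$ have strictly positive eigenvalues. Then $\hat c\ge1$, and $P$ is an irreducible unitary Verma module.*

**Lemma 3.4.** *Let $M$ be of finite type, and let $v\in M$ and $\varphi\in M^\vee$ satisfy $\varphi(v)\ne0$. If $\mathcal Uv$ and $\mathcal U\varphi$ are irreducible, then $\mathcal Uv$ is a direct summand of $M$.*

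*Proof.* Let $M'\subset M$ be the annihilator of $\mathcal U\varphi$. It is a submodule not containing $v$, and $M/M'\cong(\mathcal U\varphi)^\vee$ is irreducible. Hence $\mathcal Uv\to M/M'$ is an isomorphism. $\square$

*Proof of Theorem 3.1.* First let $P$ be a highest weight module of finite type satisfying (U1) and (U2). If it has no ground state, Proposition 3.3 applies. If it has a ground state $v$, choose $\varphi\in P^\vee$ of the same weight with $\varphi(v)\ne0$. Then $\varphi$ is also a ground state. By Proposition 3.2 and Lemma 3.4, $\mathcal Uv$ is a direct summand of $P$. Highest weight modules are indecomposable, so $P=\mathcal Uv$. In both cases $P$ is irreducible and unitary, of one of the two stated kinds.

Now let $M\ne0$ be any module of finite type satisfying (U1) and (U2). Choose a weight vector $v$ with the lowest $L_0$-eigenvalue, and $\varphi\in M^\vee$ of the same weight with $\varphi(v)\ne0$. Both are highest weight vectors. By the first paragraph and Lemma 3.4, $M=\mathcal Uv\oplus M'$ with $\mathcal Uv$ irreducible and unitary. Repeat the argument with $M'$. Each finite-dimensional subspace $\{L_0\le C\}$ is exhausted after finitely many steps, so $M$ is the direct sum of the modules obtained. $\square$

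### 3.3 The main theorem

**Theorem 3.5.** *Let $W$ be a potential and $g$ a diagonal symmetry of finite order.*

1. *$H(W,g)$ is a direct sum of irreducible unitary representations of the $N=2$ algebra of central charge $3c_W$.*
2. *The multiplicity of $S(k,\rho)$ is the dimension of the part of $\mathrm{Jac}(W_k)$ of weight $\rho-\sum_{\theta_i\ne0}(\theta_i-q_i)$.*
3. *Every summand that is not short is an irreducible Verma module. There are no such summands if $c_W<1$.*

*Proof.* Proposition 2.4 gives finite type and (U1). The two operators in (U2) are odd and preserve $\ker E_k$. This space is concentrated in one parity, so they vanish on it. Theorem 3.1 now gives parts 1 and 3.

By Proposition 3.2, an irreducible summand has a $k$-ground state of reduced charge $\rho$ exactly when it is isomorphic to $S(k,\rho)$. This state is then unique up to a scalar. So part 2 follows from (2.3). $\square$

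**Corollary 3.6.** *For every potential, $G^\pm$ generate in $H(W)$ the simple unitary $N=2$ vertex operator superalgebra of central charge $3c_W$.*

*Proof.* The vacuum is the $0$-ground state $1\in\mathrm{Jac}(W)$. Apply Proposition 3.2. $\square$

## 4. Simple singularities

### 4.1 Short modules for $\hat c<1$

Write $\hat c=1-2/h$ with $h\ge2$ real. We recover the familiar labelling of minimal model representations, in order to fix conventions.

**Lemma 4.1.** *If $S(k,\rho)$ is unitary, then $h$ and $l=h\rho$ are integers with $0\le l\le h-2$, and*

$$S\big(k,\tfrac lh\big)\cong S\big(k-l-1,\tfrac{h-2-l}h\big).$$

*Proof.* Take $k=0$ and consider the vectors $v_j$, $j\le0$, of (3.2). We have $G^+_{-j+1/2}v_j\in P_{-1,j+1}=0$. Hence

$$\|v_{j-1}\|^2=2\langle v_j,E_{j-1}v_j\rangle=2(1-j)(\rho+j/h)\,\|v_j\|^2.$$

Positivity forces $\rho=l/h$ for an integer $l\ge0$. Among these vectors, exactly $v_0,\dots,v_{-l}$ are then non-zero. The vector $v_{-l}$ is a $(-l-1)$-ground state of reduced charge $\rho-l+(l+1)\hat c=(h-2-l)/h$. This gives the isomorphism. Applying the same argument to $v_{-l}$ shows that $h-2-l$ is a non-negative integer. $\square$

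For $0\le l\le h-2$ and $m\equiv l\bmod2$, put

$$U_{l,m}:=S\big(\tfrac{l-m}2,\tfrac lh\big).$$

These modules are unitary, as they are spectral flows of the summands $S(0,l/h)$ of $H(x^h)$. The lemma reads $U_{l,m}\cong U_{h-2-l,m+h}$. Using this relation we can arrange $|m|\le l$, so that $k=(l-m)/2$ lies between $0$ and $l$.

In the bigrading of Proposition 3.2, $L_0$ acts on $S(k,\rho)$ by $t+\frac12(j+k)^2+(k+\frac12)\rho-k^2/h$. So for $|m|\le l$ the highest weight vector is $v_{-k}$, with

$$(L_0,J_0)=\Big(\frac{l(l+2)-m^2}{4h},\ \frac mh\Big).$$

These weights are distinct, so there are no further identifications.

### 4.2 The decomposition

**Theorem 4.2.** *Let $W$ be one of the potentials below, so that $c_W=1-2/h$. The eigenvalues of $R$ on $H(W)$ have the form $\bar l/h$ with $\bar l\in\{0,\dots,h-2\}$, and*

$$H(W)^{R=\bar l/h}\cong\bigoplus_lZ_{l\bar l}\,U_{l,\bar l}.$$

*The multiplicities, written as the formal sum $\sum Z_{l\bar l}\,\chi_l\bar\chi_{\bar l}$, are as follows.*

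- $\mathrm A_{h-1}$: $W=x^h$,
$$\sum_{l=0}^{h-2}|\chi_l|^2.$$
- $\mathrm D_{d+1}$: $W=x^d+xy^2$, $d\geq 3$, $h=2d$,
$$\sum_{l\text{ even}}|\chi_l|^2+\sum_{k\text{ even},\ |k|\le d-1}\chi_{d-1+k}\,\bar\chi_{d-1-k}.$$
- $\mathrm E_6$: $W=x^3+y^4$, $h=12$,
$$|\chi_0+\chi_6|^2+|\chi_3+\chi_7|^2+|\chi_4+\chi_{10}|^2.$$
- $\mathrm E_7$: $W=x^3+xy^3$, $h=18$,
$$|\chi_0+\chi_{16}|^2+|\chi_4+\chi_{12}|^2+|\chi_6+\chi_{10}|^2+|\chi_8|^2+\chi_8(\bar\chi_2+\bar\chi_{14})+(\chi_2+\chi_{14})\bar\chi_8.$$
- $\mathrm E_8$: $W=x^3+y^5$, $h=30$,
$$|\chi_0+\chi_{10}+\chi_{18}+\chi_{28}|^2+|\chi_6+\chi_{12}+\chi_{16}+\chi_{22}|^2.$$

*Proof.* By Theorem 3.5 and Lemma 4.1, each eigenspace of $R$ is a sum of modules $U_{l,m}$. In particular it contains a ground state. Replacing $k$ by $-k$ exchanges (2.3) and (2.4). So every eigenvalue of $R$ is also a reduced charge of a ground state, and has the form $\bar l/h$ by Lemma 4.1.

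Since $R-J_0$ is integral, a summand $U_{l,m}$ of this eigenspace has $m\equiv\bar l\bmod h$. It is therefore isomorphic to $U_{l',\bar l}$ for a unique $l'$. Counting ground states as in Theorem 3.5 gives

$$Z_{l\bar l}=\dim\Big\{u\in\ker E_{(l-\bar l)/2}\ :\ u\text{ has reduced charge }\tfrac lh\text{ and }R=\tfrac{\bar l}h\Big\}.$$

The matrix $Z$ is symmetric, and its diagonal lists the weights of $\mathrm{Jac}(W)$. It remains to evaluate (2.3) and (2.4) for $1\le k\le(h-2)/2$, and to keep the pairs $(l,\bar l)=(h\rho,hR)$ with $l-\bar l=2k$.

In type A the pair is $(k-1,h-k-1)$, which is never kept.

In type D we have $h\theta_x=2k$. For odd $k$, $h\theta_y=d-k$, and the pair $(k-1,2d-k-1)$ is not kept. For even $k$, $h\theta_y=2d-k$, and the pair $(d-1+k,d-1-k)$ is kept.

In types $\mathrm E_6$, $\mathrm E_7$, $\mathrm E_8$ the values of $(hq_x,hq_y)$ are $(4,3)$, $(6,4)$, $(10,6)$. The pairs kept, each with multiplicity one, are these:

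| $k$ | $\mathrm E_6$ | $\mathrm E_7$ | $\mathrm E_8$ |
|---|---|---|---|
| 2 | (7,3) | (10,6) | (16,12) |
| 3 | (6,0), (10,4) | (8,2), (14,8) | (12,6), (22,16) |
| 4 | | (12,4) | (18,10) |
| 5 | | | (10,0), (16,6), (22,12), (28,18) |
| 8 | | (16,0) | (22,6) |
| 9 | | | (18,0), (28,10) |
| 14 | | | (28,0) |

Adding the transposed pairs and the diagonal gives the stated sums. $\square$

### 4.3 Comparison to conformal field theory

The five expressions are the $\widehat{\mathfrak{su}}(2)$ modular invariants of [CIZ]. The corresponding $N=2$ minimal model [Ge] pairs the left-moving module $U_{l,m}$ with the right-moving module $U_{\bar l,m}$, with multiplicity $Z_{l\bar l}$. Its right-moving chiral primaries have $m=\bar l$. So Theorem 4.2 gives exactly the predicted space of states, with both charges. Type A is the theorem of [FS].

In types $\mathrm D_{2j}$, $\mathrm E_6$ and $\mathrm E_8$, the subalgebra $H(W)^{R=0}$ is respectively

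$$U_{0,0}\oplus U_{h-2,0},\qquad U_{0,0}\oplus U_{6,0},\qquad U_{0,0}\oplus U_{10,0}\oplus U_{18,0}\oplus U_{28,0}.$$

These are the objects matched in [RC, CRCR] with the algebras $X^\dagger\otimes X$, where $X$ is a matrix factorization giving an orbifold equivalence with type A. Here they arise as vertex algebras built from $W$ itself.

## 5. Further examples: Calabi-Yau manifolds

Let $X$ be a compact complex manifold of dimension $n$ with a nowhere vanishing holomorphic $n$-form $\omega$. We recall the facts we need about its chiral de Rham complex $\Omega^{\mathrm{ch}}_X$ from [MSV].

In coordinates with $\omega=dx_1\wedge\dots\wedge dx_n$, this sheaf is obtained from $\mathcal F$ by replacing polynomials in the $x_{i,0}$ with holomorphic functions. The holomorphic forms embed in it by $dx_i\mapsto\eta_{i,-1}$. The fields (2.1) with all $q_i=0$ are globally defined and give an $N=2$ action with $\hat c=n$. Each joint eigensheaf of $L_0$ and $J_0$ has a finite filtration whose quotients are vector bundles.

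**Theorem 5.1.** *The $\mathcal U$-module $H^*(X,\Omega^{\mathrm{ch}}_X)$ is unitary if and only if all maps $\partial:H^j(X,\Omega^i_X)\to H^j(X,\Omega_X^{i+1})$ vanish. In particular, it is unitary if $X$ is Kähler.*

*Proof.* Formula (2.5) with $q_i=p_i=0$ shows that each $E_k$ has non-negative integer eigenvalues on the sheaf. This gives (U1). It also shows that only finitely many joint eigensheaves have $L_0\le C$. Since $X$ is compact, the cohomology is of finite type.

The kernel of $E_{-1}$ is the sheaf of holomorphic forms. On it, $G^+_{1/2}$ acts as zero and $G^-_{-1/2}$ acts as $2\partial$. So (U2) for $k=-1$ is the stated condition.

By the boson-fermion correspondence, the field of the global section $\omega$ is

$$\psi_1(z)\cdots\psi_n(z)=\Sigma\,z^{-J_0}\exp\Big(-\sum_{m>0}\frac{J_{-m}}mz^m\Big)\exp\Big(\sum_{m>0}\frac{J_m}mz^{-m}\Big).$$

Here $\Sigma$ is invertible and commutes with the even free-field modes. Conjugation by it shifts the indices of all odd modes by one unit, up to a common sign. The formula expresses $\Sigma$ through globally defined fields, so it is an automorphism of the underlying sheaf of vector spaces; compare [Bou]. It implements spectral flow on the $G^\pm_r$ up to sign. Hence the conditions (U2) for different $k$ are equivalent, and Theorem 3.1 applies.

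On a compact Kähler manifold the maps $\partial$ vanish by Hodge theory. $\square$

For K3 surfaces, a unitarity theorem for the cohomology of an associated graded sheaf was proved by Song [So]. Some hypothesis on $X$ is needed: the Iwasawa manifold has a non-closed holomorphic $1$-form, so its chiral de Rham cohomology is not unitary.

## Outlook

Theorem 3.5 concerns the action of the $N=2$ algebra. It does not give a Hermitian structure compatible with all fields of $H(W)$. For $c_W\ge1$ it also leaves the multiplicities of the Verma modules undetermined.

Unitarity of the right-moving sector predicts the further bound $0\le R\le c_W$ on all of $H(W)$. For simple singularities this is contained in Theorem 4.2, but we have not proved it in general. A derivation of $\mathrm{Jac}(W)$ of weight $w$ lifts to a class in $H(W)$ with $E_0=1$ and $R=w$. So the bound would extend Yau's conjecture on derivations of negative weight, recently proved in [CLYZ, Ma], to all levels.

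Finally, the modules $H(W,g)$ correspond to defects that come from symmetries. One would like to attach such modules to more general matrix factorizations, and to obtain the tensor equivalences of [DRCR, RCW] in this way.

## Appendix A. Proof of Proposition 3.3

Let $v$ be the highest weight vector of $P$, of weight $(\Delta,\rho)$.

*Step 1: all $A_r$ are positive.* Put $w_0=v$ and $w_{j+1}=G^+_{-j-1/2}w_j$. A non-zero weight vector of charge $\rho+i$ in $P$ has $L_0\ge\Delta+i^2/2$. The vector $G^-_{j+1/2}w_j$ has charge $\rho+j-1$ and $L_0=\Delta+\frac12(j-1)^2-1$, so it vanishes. Therefore

$$G^-_{j+1/2}w_{j+1}=2E_jw_j=A_{j+1/2}\,w_j.$$

If $w_j\ne0$, the hypothesis gives $A_{j+1/2}>0$, and hence $w_{j+1}\ne0$. By induction, $A_r>0$ for all $r>0$. The automorphism $G^\pm\mapsto G^\mp$, $J\mapsto-J$, $L\mapsto L$ exchanges $E_k$ and $E_{-k-1}$, and gives the same conclusion for $r<0$.

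Letting $r\to\pm\infty$, we see that $\hat c\ge1$, and that $\rho=0$ if $\hat c=1$.

*Step 2: irreducibility.* By Step 1 we can choose $r\in\mathbb Z+\frac12$ with $|\rho-r(\hat c-1)|\le\frac12(\hat c-1)$. Then

$$B_{a,b}=(\hat c-1)A_r-\big(\rho-r(\hat c-1)\big)^2+\tfrac14\big((\hat c-1)a+b\big)^2>0.$$

By Theorem 1.4 the Verma module is irreducible, so it equals $P$.

*Step 3: positivity.* We use the usual deformation argument, as in [BFK]. Replace $(\hat c,\Delta,\rho)$ by $(\hat c+s,\Delta+s,\rho)$ with $s\ge0$. This increases every $A_r$. By Step 2, the Gram matrix of each weight space of the Verma module is non-singular for all $s\ge0$. Its signature is therefore constant.

Rescale all generators of non-zero index by $s^{-1/2}$, and let $s\to\infty$. The bracket of a rescaled generator of positive index with its adjoint tends to a positive constant. The brackets of non-adjoint rescaled generators tend to zero. So in the basis of rescaled ordered monomials, each Gram matrix tends to that of a Fock space, which is diagonal and positive. Hence it is positive definite at $s=0$. $\square$

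## References

- [Bor] L. Borisov, *Berglund–Hübsch mirror symmetry via vertex algebras*, Commun. Math. Phys. 320 (2013).
- [Bou] E. Bouaziz, *Spectral flow equivariance for Calabi-Yau sigma models*, preprint.
- [BFK] W. Boucher, D. Friedan, A. Kent, *Determinant formulae and unitarity for the N=2 superconformal algebras in two dimensions or exact results on string compactification*, Phys. Lett. B 172 (1986).
- [CIZ] A. Cappelli, C. Itzykson, J.-B. Zuber, *The A-D-E classification of minimal and $A_1^{(1)}$ conformal invariant theories*, Commun. Math. Phys. 113 (1987).
- [CLYZ] B. Chen, Z. Liu, S. S.-T. Yau, H. Zuo, *Non-existence of negative weight derivations on Jacobian algebras*, arXiv:2610.25615.
- [CRCR] N. Carqueville, A. Ros Camacho, I. Runkel, *Orbifold equivalent potentials*, arXiv:1311.3354.
- [DAY] P. Di Francesco, O. Aharony, S. Yankielowicz, *Elliptic genera and the Landau-Ginzburg approach to N=2 orbifolds*, Nucl. Phys. B 411 (1994).
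- [De] M. Dedushenko, *Chiral algebras in Landau-Ginzburg models*, arXiv:1511.04372.
- [DRCR] A. Davydov, A. Ros Camacho, I. Runkel, *N=2 minimal conformal field theories and matrix bifactorisations of $x^d$*, Commun. Math. Phys. 357 (2018).
- [FGLS] P. Fré, L. Girardello, A. Lerda, P. Soriani, *Topological first-order systems with Landau-Ginzburg interactions*, Nucl. Phys. B 387 (1992).
- [FMS] D. Friedan, E. Martinec, S. Shenker, *Conformal invariance, supersymmetry and string theory*, Nucl. Phys. B 271 (1986).
- [FS] B. Feigin, A. Semikhatov, *Free-field resolutions of the unitary N=2 super-Virasoro representations*, arXiv:hep-th/9810059.
- [FST] B. Feigin, A. Semikhatov, I. Tipunin, *Equivalence between chain categories of representations of affine sl(2) and N=2 superconformal algebras*, J. Math. Phys. 39 (1998).
- [Ge] D. Gepner, *Space-time supersymmetry in compactified string theory and superconformal models*, Nucl. Phys. B 296 (1988).
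- [GM] V. Gorbounov, F. Malikov, *Vertex algebras and the Landau-Ginzburg/Calabi-Yau correspondence*, arXiv:math/0308114.
- [KW] V. Kac, M. Wakimoto, *Quantum reduction and representation theory of superconformal algebras*, Adv. Math. 185 (2004).
- [KYY] T. Kawai, Y. Yamada, S.-K. Yang, *Elliptic genera and N=2 superconformal field theory*, Nucl. Phys. B 414 (1994).
- [Li] H. Li, *Local systems of twisted vertex operators, vertex operator superalgebras and twisted modules*, Contemp. Math. 193 (1996).
- [LVW] W. Lerche, C. Vafa, N. Warner, *Chiral rings in N=2 superconformal theories*, Nucl. Phys. B 324 (1989).
- [Ma] G. Ma, *Non-existence of negative weight derivations of the moduli algebras of isolated weighted homogeneous hypersurface singularities*, arXiv:2610.25177.
- [Mar] E. Martinec, *Algebraic geometry and effective Lagrangians*, Phys. Lett. B 217 (1989).
- [MSV] F. Malikov, V. Schechtman, A. Vaintrob, *Chiral de Rham complex*, Commun. Math. Phys. 204 (1999).
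- [PV] A. Polishchuk, A. Vaintrob, *Chern characters and Hirzebruch-Riemann-Roch formula for matrix factorizations*, Duke Math. J. 161 (2012).
- [RC] A. Ros Camacho, *Matrix factorizations and the Landau-Ginzburg/conformal field theory correspondence*, arXiv:1507.06494.
- [RCW] A. Ros Camacho, T. Wasserman, *Landau-Ginzburg/conformal field theory correspondence for $x^d$ and module tensor categories*, arXiv:2206.01045.
- [So] B. Song, *Chiral Hodge cohomology and Mathieu moonshine*, Int. Math. Res. Not. (2022).
- [Va] C. Vafa, *String vacua and orbifoldized LG models*, Mod. Phys. Lett. A 4 (1989).
- [VW] C. Vafa, N. Warner, *Catastrophes and the classification of conformal theories*, Phys. Lett. B 218 (1989).
- [Wi] E. Witten, *On the Landau-Ginzburg description of N=2 minimal models*, arXiv:hep-th/9304026.

## Summary

The Landau-Ginzburg/conformal field theory correspondence predicts that the vertex algebra of a quasi-homogeneous isolated singularity is a unitary representation of the $N=2$ superconformal algebra. We prove this for all potentials and all their diagonally twisted sectors, and determine the multiplicities of the short representations. For simple singularities we obtain the complete decomposition, whose multiplicities are the ADE modular invariants. The same unitarity criterion applies to the chiral de Rham cohomology of every compact Kähler manifold with trivial canonical bundle.
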